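\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ld}{\underline{d}}
\newcommand{\ud}{\overline{d}}
\newcommand{\Mo}{\mathsf{M}}
\newcommand{\Rw}{\mathsf{R}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}

\begin{document}

\title[The Smoothness Threshold for Exact Dimensionality]
{The Smoothness Threshold for Exact Dimensionality and the Eckmann--Ruelle Conjecture}
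\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37C45, 37D25, 28A80}
\keywords{exact dimensional measure, hyperbolic measure, iterated function system}

\begin{abstract}
The Eckmann--Ruelle conjecture, proved by Barreira, Pesin and Schmeling for
diffeomorphisms with H\"older continuous derivative, says that ergodic
hyperbolic measures are exact dimensional. The same property holds for
stationary measures of affine and of conformal iterated function systems
(IFSs), but it can fail for bi-Lipschitz ones. This paper concerns the range
between Lipschitz and H\"older differentiable maps. We construct a strongly
separated IFS of two $C^1$ diffeomorphisms of the plane whose stationary
measure is not exact dimensional, answering a question of Baker, Banaji, Feng,
Lai and Xiong. The main theorem locates the threshold for diffeomorphisms. On a
closed manifold of dimension at least two, a modulus of continuity for the
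derivative forces all ergodic hyperbolic measures to be exact dimensional if
and only if it is H\"older. In particular, the $C^1$ version of the conjecture
is false, already on surfaces.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

The dimension of an invariant measure can be defined in many ways. Young
\cite{Y} showed that the usual definitions agree when the mass of a small ball
about a typical point behaves like a fixed power of its radius. This power law
is known to hold for sufficiently smooth hyperbolic systems, and it is known to
fail for some non-differentiable ones. Our purpose is to find where the change
takes place.

For a Borel probability measure $\mu$ on a metric space, the {\it lower} and
{\it upper local dimensions} at a point $z$ are
\[
\ld_\mu(z):=\liminf_{r\to0}\frac{\log\mu(B(z,r))}{\log r},\qquad
\ud_\mu(z):=\limsup_{r\to0}\frac{\log\mu(B(z,r))}{\log r}.
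\]

\begin{definition}
The measure $\mu$ is {\bf exact dimensional} if $\ld_\mu$ and $\ud_\mu$ are
equal to the same constant $\mu$-almost everywhere.
\end{definition}

Two kinds of measures are considered. An ergodic invariant probability measure
of a $C^1$ diffeomorphism is {\it hyperbolic} if none of its Lyapunov exponents
is zero. An {\it iterated function system} (IFS) is a finite set $\{f_i\}$ of
contractions of $\R^d$. By Hutchinson \cite{Hu} it has a unique {\it
attractor}, a non-empty compact set with $A=\bigcup f_i(A)$. For each
probability vector $(p_i)$ it also has a unique {\it stationary measure}
$\mu=\sum p_i(f_i)_*\mu$. The IFS is {\it strongly separated} if the sets
$f_i(A)$ are pairwise disjoint.

The following theorem confirmed a conjecture of Eckmann and Ruelle \cite{ER}.

\begin{theorem}[Barreira, Pesin and Schmeling \cite{BPS}] \label{thm:BPS}
Every ergodic hyperbolic measure of a $C^{1+\alpha}$ diffeomorphism of a closed
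manifold, $\alpha>0$, is exact dimensional.
\end{theorem}

Stationary measures are exact dimensional for conformal $C^1$ IFSs \cite{FH}
and for affine IFSs \cite{BK,F}. Baker, Banaji, Feng, Lai and Xiong found a
bi-Lipschitz IFS for which this fails. They left the following question open
\cite[Question 1.5 and Section 1.5]{BBFLX}.

\begin{question} \label{q:ifs}
Is every stationary measure of an IFS of differentiable contractions of $\R^d$
exact dimensional?
\end{question}

The answer is negative even when the derivatives are continuous and invertible.

\begin{example} \label{ex:intro}
Theorem~\ref{thm:ifs}(a) gives a strongly separated IFS $\{g,f\}$ of $C^1$
diffeomorphisms of $\R^2$ such that, at every point of the attractor,
\[
Dg=\frac1{30}\begin{pmatrix}1&0\\0&1\end{pmatrix},\qquad
Df=\frac1{30}\begin{pmatrix}1&0\\0&1/2\end{pmatrix}.
\]
The stationary measure $\mu$ with equal weights satisfies, almost everywhere,
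\[
\ld_\mu=\frac{\log2}{\log(30\sqrt2)}\;<\;\frac{\log 2}{\log 30}=\ud_\mu .
\]
\end{example}

Lyapunov exponents and local dimensions make sense for every $C^1$
diffeomorphism, so the hypothesis of Theorem~\ref{thm:BPS} raises a similar
question. We state it in a quantitative form.

\begin{definition}
A {\bf modulus} is a continuous, concave, nondecreasing function
$\Omega:[0,\infty)\to[0,\infty)$ that vanishes exactly at $0$. It is
{\bf H\"older} if $\Omega(r)=O(r^\alpha)$ as $r\to0$, for some $\alpha>0$.
A $C^1$ map $\Phi$ is of {\bf class $C^{1,\Omega}$} if, locally in smooth
charts, $\|D\Phi(z)-D\Phi(z')\|=O(\Omega(|z-z'|))$.
\end{definition}

\begin{question} \label{q:er}
Does Theorem~\ref{thm:BPS} hold for $C^1$ diffeomorphisms? If not, for which
moduli $\Omega$ does it hold in the class $C^{1,\Omega}$?
\end{question}

The main result, Theorem~\ref{thm:main}, says that in each dimension $d\ge2$ it
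holds for the H\"older moduli and for no others.

\section{Organization - Previous and New Results} \label{sec:org}

The remaining sections, and the earlier work on which they draw, are described
below.

\begin{itemize}
\item (Section~\ref{sec:pre}: Moduli and Smooth Extensions)

Three standard facts used in the constructions are recorded.
\vskip 2mm

\item (Section~\ref{sec:ifs}: Long Runs, Stationary Measures, and Horseshoes)

Theorem~\ref{thm:ifs} answers Question~\ref{q:ifs}, and
Corollary~\ref{cor:horse} gives a $C^1$ horseshoe whose measure of maximal
entropy is not exact dimensional. By \cite{FH}, no IFS of $C^1$
diffeomorphisms of the line behaves in this way. The closest earlier example is
the bi-Lipschitz one of \cite[Theorem 1.6]{BBFLX}. As in that paper, we first
prescribe the geometry of the cylinder sets and then read off the maps. The
companion question of \cite{BBFLX} on box dimension was recently answered by a
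self-affine set \cite{SA}, but by \cite{F} no affine system can answer
Question~\ref{q:ifs}.

The guiding idea comes from Le\'sniak, Snigireva, Strobin and Vince
\cite{LSSV}. They study an IFS with a distinguished similarity $g$ through the
induced system of maps $g^m\circ f$, $m\ge0$. The existence of a limiting
attractor is then decided by the whole family of powers $g^m$, on which a very
small change of $g$ can have a large effect. In \cite[Example 5.4]{LSSV} the
map $g$ rotates the $k$th coordinate of $\ell^\infty(\mathbb C)$ by $\pi/(2k)$.
A run of length $k$ makes a quarter turn in that coordinate, and the limit
fails to exist. We replace their infinitely many coordinates by infinitely many
ranges of scale in the plane. In the $k$th range, a run of $m_k$ applications
of $g$ turns horizontal vectors into almost vertical ones. Exchanging two
Lyapunov directions by a $C^1$-small perturbation is itself a device of
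Ma\~n\'e and Bochi \cite{Bo}. Here the exchange occurs only at positive scales,
and the derivative on the attractor is unchanged.
\vskip 2mm

\item (Section~\ref{sec:main}: The Threshold for Hyperbolic Measures)

Theorem~\ref{thm:main} answers Question~\ref{q:er}. On the positive side,
Theorem~\ref{thm:BPS} was preceded by the work of Young \cite{Y} on surfaces
and of Ledrappier and Young \cite{LY}. Dimension estimates for $C^1$
diffeomorphisms with a dominated splitting are in \cite{WC}. The earlier
counterexamples known to us have a zero exponent \cite{LM}, or concern a
H\"older homeomorphism \cite{PW} or a Lipschitz expanding map \cite{BBFLX}.
Pugh \cite{Pu} and Bonatti, Crovisier and Shinohara \cite{BCS} showed that
Pesin's stable manifold theorem fails in class $C^1$. This rules out the known
proof of Theorem~\ref{thm:BPS} in that class, but not its conclusion. Our
example combines long runs with Moore's realization \cite{Mo} of machines with
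a tape as diffeomorphisms of the plane.
\vskip 2mm

\item (Section~\ref{sec:op}: Open Problems)

Three questions not settled by our examples are stated.
\end{itemize}

\section{Moduli and Smooth Extensions} \label{sec:pre}

Throughout, $|\cdot|$ is the maximum norm on $\R^d$, and balls are closed balls
in this norm. The choice of norm does not affect local dimensions. For a map
$\phi$, we write $\|D^j\phi\|$ for the supremum of the operator norm of its
$j$th derivative. If $h:\R^d\to\R^d$ is $C^1$ and $\|Dh\|\le1/2$, then $\id+h$
is a diffeomorphism.

\begin{lemma} \label{lem:mod}
Let $\Omega$ be a modulus.
\begin{itemize}
\item[(a)] If $\|D\phi\|\le\eta$ and $\|D^2\phi\|\le\eta/s$, then
\[
\|D\phi(z)-D\phi(z')\|\le\frac{2\eta}{\Omega(s)}\,\Omega(|z-z'|).
\]
\item[(b)] If $\Omega$ is not H\"older, $0<\theta<1$ and $\alpha>0$, then
$\Omega(\theta^n)\ge\theta^{\alpha n}$ for infinitely many $n\in\N$.
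\end{itemize}
\end{lemma}

\begin{proof}
With $r=|z-z'|$, the left side in (a) is at most $2\eta\min\{1,r/s\}$. By
concavity and monotonicity, $\min\{1,r/s\}\le\Omega(r)/\Omega(s)$. If (b)
failed, monotonicity would give $\Omega(r)\le(r/\theta)^\alpha$ for all small
$r$.
\end{proof}

\begin{lemma} \label{lem:smooth}
Let $K_1,\dots,K_N\subset\R^2$ be compact sets at mutual distances at least
$\delta$, and let $v_1,\dots,v_N$ be vectors of norm at most $V$. There is a
$C^\infty$ map $\phi$ that equals $v_i$ near $K_i$, vanishes outside the
$\delta$-neighborhood of $\bigcup K_i$, and satisfies
$\|D^j\phi\|\le CV\delta^{-j}$ for $j=0,1,2$. The constant $C$ is absolute.
\end{lemma}

\begin{proof}
Take the function equal to $v_i$ on the $\delta/3$-neighborhood of $K_i$ and to
$0$ elsewhere, and convolve it with a standard mollifier of radius $\delta/6$.
\end{proof}

The last fact is a case of the disc theorem of Palais and Cerf; see
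\cite[Chapter 8, Section 3]{Hi}.

\begin{lemma} \label{lem:disc}
Let $Q_1,\dots,Q_N$ be pairwise disjoint closed boxes in $\R^d$, $d\ge2$. Let
$S_1,\dots,S_N$ be affine maps of positive determinant such that the sets
$S_i(Q_i)$ are pairwise disjoint. Then there is a $C^\infty$ diffeomorphism of
$\R^d$ that equals $S_i$ near each $Q_i$ and is the identity outside a compact
set.
\end{lemma}

\section{Long Runs, Stationary Measures, and Horseshoes} \label{sec:ifs}

Words in this section are over the alphabet $\{0,1\}$. The length of a word $w$
is $|w|$, the prefix of length $n$ of a word or sequence $\omega$ is
$\omega|n$, and $[w]\subseteq\{0,1\}^\N$ is the cylinder of $w$. The letters
$0$ and $1$ correspond to the maps $g=f_0$ and $f=f_1$.

Fix a $C^\infty$ function $\chi:\R^2\to[0,1]$ that equals $1$ on $B(0,1/6)$ and
is supported in $B(0,1/3)$. Let $K\ge1$ bound $\|D\chi\|$ and $\|D^2\chi\|$.
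Given $b\ge1$ and $0<c<1$, set
\[
B_0:=\diag(1,b),\quad B_1:=\diag(1,c),\quad
t:=\frac1{10(b+1/c)},\quad \theta:=\frac{tc}2,\quad \e_*:=\frac c{2K}.
\]
Let $\e_*\ge\e_0\ge\e_1\ge\cdots$ be positive numbers tending to $0$. We
consider families of vectors $u(w)\in\R^2$, one for each word, with
$u(\emptyset)=(1,0)$ and with the following two properties for all words $w$
and letters $i$:
\begin{enumerate}
\item[(H1)] $|u(wi)|\le(b+1/c)\,|u(w)|$;
\vskip 1mm
\item[(H2)] $|u(iw)-B_iu(w)|\le\e_{|w|}\,|u(w)|$.
\end{enumerate}
The vector $t^{|w|}u(w)$ will separate the two halves of the cylinder $[w]$.
Condition (H1) keeps the cylinders apart, and (H2) makes the maps
differentiable.

\begin{proposition} \label{prop:real}
Assume (H1) and (H2), and define
\[
\pi(\omega):=\sum_{n\ge0}\omega_{n+1}\,t^n\,u(\omega|n),
\qquad\omega\in\{0,1\}^\N .
\]
There is a strongly separated IFS $\{f_0,f_1\}$ of $C^1$ diffeomorphisms of
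$\R^2$ with the following properties.
\begin{enumerate}
\item[(i)] $f_i(\pi(\omega))=\pi(i\omega)$ and $Df_i(\pi(\omega))=tB_i$ for all
$i$ and $\omega$.
\item[(ii)] If $\e_n=O(\Omega(\theta^n))$ for a modulus $\Omega$, then $f_0$
and $f_1$ are of class $C^{1,\Omega}$.
\item[(iii)] Let $\nu$ be an ergodic shift-invariant probability measure of
entropy $h$, and let $\mu=\pi_*\nu$. For $\nu$-almost every $\omega$,
\[
\ld_\mu(\pi\omega)=\frac h{\log\frac1t-\liminf\frac1n\log|u(\omega|n)|},\qquad
\ud_\mu(\pi\omega)=\frac h{\log\frac1t-\limsup\frac1n\log|u(\omega|n)|}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Put $r(w):=t^{|w|}|u(w)|$. By (H2) we have $|u(iw)|\ge\frac c2|u(w)|$. Together
with (H1) this gives
\begin{equation} \label{eq:r}
r(wi)\le r(w)/10,\qquad \theta^{|w|}\le r(w)\le10^{-|w|}.
\end{equation}
Define points $p(\emptyset):=0$ and $p(wi):=p(w)+i\,t^{|w|}u(w)$, and balls
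\[
I_{wi}:=B\big(p(wi),r(w)/6\big)\subset O_{wi}:=B\big(p(wi),r(w)/3\big).
\]
The balls $O_{w0}$ and $O_{w1}$ are disjoint. Also $O_{wij}\subset I_{wi}$,
because $\frac43r(wi)<\frac16r(w)$. Hence the sets $O_v\setminus I_v$, over all
non-empty words $v$, are pairwise disjoint. The point
$\pi(\omega)=\lim p(\omega|n)$ lies in $I_v$ if $v$ is a prefix of $\omega$,
and lies outside $O_v$ otherwise.

Let $S_i(z):=tB_iz+(i,0)$ and $f_i:=S_i+E_i$, where
\[
E_i(z):=\sum_w t^{|w|+1}\big(u(iw)-B_iu(w)\big)\,
\chi\Big(\frac{z-p(w1)}{r(w)}\Big).
\]
By (H2), the term $\phi$ indexed by a word $w$ of length $n$ satisfies
\[
\|\phi\|\le t\e_nr(w),\qquad \|D\phi\|\le Kt\e_n,\qquad
\|D^2\phi\|\le Kt\e_n/r(w).
\]
Terms indexed by words of equal length have disjoint supports, so the series
converges uniformly. At each point at most one term has non-zero derivative,
and $\e_n\to0$. So the series converges in $C^1$, and $\|DE_i\|\le Kt\e_*$.

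At $\pi(\omega)$ all terms have zero derivative. The factor $\chi$ there equals
$1$ if $w1$ is a prefix of $\omega$, and $0$ otherwise. This gives (i). At most
two terms contribute to $DE_i(z)-DE_i(z')$, so (ii) follows from
Lemma~\ref{lem:mod}(a) and \eqref{eq:r}.

We may write
\begin{equation} \label{eq:factor}
f_i=S_i\circ(\id+h_i),\qquad h_i:=(tB_i)^{-1}E_i,\qquad \|Dh_i\|\le1/2 .
\end{equation}
Thus $f_i$ is a diffeomorphism with Lipschitz constant at most
$\frac32tb\le\frac3{20}$, and it is a contraction for the Euclidean norm as
well. By (i) the attractor is the range of $\pi$. Its two pieces lie in the
disjoint balls $I_0$ and $I_1$.

It remains to prove (iii). For $\omega\ne\omega'$ with longest common prefix
$w$, set $\varrho(\omega,\omega'):=r(w)$. This is an ultrametric. One of
$\pi\omega,\pi\omega'$ lies in $I_{w0}$ and the other in $I_{w1}$, so
$\frac23\varrho\le|\pi\omega-\pi\omega'|\le\frac43\varrho$. Local dimensions
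may therefore be computed with $\varrho$. For
$r(\omega|n)\le s<r(\omega|n-1)$, the $\varrho$-ball of radius $s$ about
$\omega$ is $[\omega|n]$. By the Shannon--McMillan--Breiman theorem its measure
is $e^{-hn+o(n)}$, almost surely. Letting $s$ approach either end of this range
gives the two formulas.
\end{proof}

The next lemma produces the vectors $u(w)$. Each letter adds a small vertical
component. A long run of zeros builds this component up until the horizontal
one is relatively so small that (H2) allows it to be removed.

\begin{lemma} \label{lem:turn}
Let $m_k$ and $N_k$, $k\ge1$, be integers with $2\le m_k\le N_k$ and
$m_{k+1}>kN_k$, and suppose that
\begin{equation} \label{eq:run}
\e_{N_k}^2\,(1+b+\dots+b^{m_k-2})\ge1\qquad\text{for all }k.
\end{equation}
Then there are vectors $u(w)$ that satisfy (H1) and (H2) and have the following
property. Let $\tau_k(\omega)$ be the least $n$ such that $\omega|n$ ends with
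$0^{m_k}$. Let $\nu$ be an ergodic measure such that
\[
\gamma:=-\nu[0]\log b-\nu[1]\log c>0
\]
and such that, almost surely, $2\tau_k\le N_k$ for all large $k$. Then, almost
surely,
\[
\liminf_{n\to\infty}\tfrac1n\log|u(\omega|n)|=-\gamma,\qquad
\limsup_{n\to\infty}\tfrac1n\log|u(\omega|n)|=0 .
\]
\end{lemma}

\begin{proof}
Put $b_0:=b$, $b_1:=c$ and $\beta(w):=\prod_p b_{w_p}$. Let
\[
x(w):=\max\big(\{0\}\cup
\{N_k-|v| : k\ge1,\ v\text{ is a suffix of }w\text{ beginning with }0^{m_k}\}\big),
\]
where $v=w$ is allowed. Define $u(w):=(X(w),Y(w))$ by
\[
X(w):=c^{x(w)},\qquad Y(\emptyset):=0,\qquad Y(iw):=b_iY(w)+\e_{|w|}X(w).
\]
For $|w|=n$ this means that
\begin{equation} \label{eq:Y}
Y(w)=\sum_{p=1}^n\beta(w|p-1)\,\e_{n-p}\,X(w_{p+1}\cdots w_n).
\end{equation}
Note that $X(w)\le X(v)\le1$ for every suffix $v$ of $w$.

We first check (H1). From $x(wi)\ge x(w)-1$ we get $X(wi)\le X(w)/c$. Let
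$n\ge1$. Each of the first $n$ terms of $Y(wi)$ is at most $1/c$ times the
corresponding term of $Y(w)$. The remaining term $\beta(w)\e_0$ is at most $b$
times the last term of $Y(w)$. Hence $Y(wi)\le(b+1/c)Y(w)$. For $n=0$ we have
$|u(i)|=1$.

For (H2), observe that
\[
u(iw)-B_iu(w)=\big(X(iw)-X(w),\ \e_nX(w)\big).
\]
Only the case $X(iw)<X(w)$ needs attention. In that case $iw$ begins with
$0^{m_k}$ for some $k$ with $n<N_k$. The first $m_k-1$ terms of \eqref{eq:Y}
then give
\[
\e_nY(w)\ge\e_{N_k}^2(1+b+\dots+b^{m_k-2})X(w)\ge X(w)\ge|X(iw)-X(w)|.
\]

Now let $\omega$ be typical for $\nu$. By the ergodic theorem
$\beta(\omega|n)=e^{-\gamma n+o(n)}$, so $T:=\sum_{n\ge0}\beta(\omega|n)$ is
finite. By \eqref{eq:Y},
\[
\e_0\,\beta(\omega|n-1)\le|u(\omega|n)|\le T .
\]
So both limits in the statement lie in $[-\gamma,0]$.

If $n=m_{k+1}-1$, then $x(\omega|n)\le N_k\le n/k$. Hence
$|u(\omega|n)|\ge c^{n/k}$, and the upper limit is $0$.

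If $n=\tau_k$ and $2\tau_k\le N_k$, then every suffix $v$ of $\omega|n$ of
length at least $m_k$ has $x(v)\ge N_k-m_k\ge n$. Therefore
$X(\omega|n)\le c^n$, and the terms of \eqref{eq:Y} with $p\le n-m_k$ sum to at
most $Tc^n$. Each other term is at most $\beta(\omega|n)$, because the last
$m_k$ letters are zeros and $b\ge1$. Since $c\le e^{-\gamma}$, we obtain
$|u(\omega|n)|\le e^{-\gamma n+o(n)}$ along these $n$. Thus the lower limit is
$-\gamma$.
\end{proof}

\begin{theorem} \label{thm:ifs}
In each of the following cases there are a strongly separated IFS $\{g,f\}$ of
$C^1$ diffeomorphisms of $\R^2$ and a measure $\mu$ on its attractor such that
$\ld_\mu<\ud_\mu$ almost everywhere.
\begin{enumerate}
\item[(a)] $Dg$ is a constant similarity on the attractor, and $\mu$ is the
stationary measure with equal weights.
\item[(b)] The maps are of class $C^{1,\Omega}$, where
$\Omega(r)=|\log r|^{-s}$ near $0$ for a given $s>0$, and $\mu$ is the
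stationary measure with equal weights.
\item[(c)] The maps are of class $C^{1,\Omega}$ for a given modulus $\Omega$
that is not H\"older, and $\mu$ is the image of an ergodic shift-invariant
measure under the coding map.
\end{enumerate}
\end{theorem}

\begin{proof}
In each case we verify the hypotheses of Lemma~\ref{lem:turn} for a measure
$\nu$ of entropy $h>0$. Proposition~\ref{prop:real} then gives, almost
everywhere,
\[
\ld_\mu=\frac h{\log(1/t)+\gamma}<\frac h{\log(1/t)}=\ud_\mu .
\]

For (a) and (b), let $\nu$ be the Bernoulli measure with equal weights. Take
$m_1$ large, $N_k:=4^{m_k}$ and $m_{k+1}:=kN_k+1$. Inspecting consecutive
disjoint blocks of length $m_k$ shows that $\tau_k$ has mean at most
$m_k2^{m_k}$. Hence $\nu\{2\tau_k>N_k\}\le2m_k2^{-m_k}$, and the
Borel--Cantelli lemma applies.

In case (a), take $b=1$ and $c=1/2$. Let $\e_n:=(m_k-1)^{-1/2}$, where $k$ is
least with $n\le N_k$. Then \eqref{eq:run} holds, $t=1/30$ and
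$\gamma=\frac12\log2$. This is Example~\ref{ex:intro}.

In case (b), take $b=17^s$, $c=1/(2b)$ and $\e_n:=\e_*(n+1)^{-s}$. The left
side of \eqref{eq:run} is at least $\e_*^2(4^{m_k}+1)^{-2s}17^{s(m_k-2)}$,
which exceeds $1$ if $m_1$ is large. Again $\gamma=\frac12\log2$, and
$\e_n=O(\Omega(\theta^n))$.

In case (c), take $b=2$, $c=1/8$ and $\e_n:=\min\{\e_*,\Omega(\theta^n)\}$. By
Lemma~\ref{lem:mod}(b), for each $k$ there are arbitrarily large $m$ with
$\e_{8^km}\ge2^{-m/4}$. Choose $m_k\ge4$ recursively among them, with
$N_k:=8^km_k$ and $m_{k+1}>kN_k$. Then \eqref{eq:run} holds.

The measure in this case comes from choosing maps of the induced system
$\{g^m\circ f\}$ independently. Concatenate independent words $0^M1$, where
$M=m_k$ with probability $2^{-k}/m_k$ and $M=0$ with the remaining probability.
These words have mean length $2$. Let $\nu$ be the law of the stationary
version of this renewal process. It is ergodic, has positive entropy by
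Abramov's formula, and satisfies $\nu[0]=\nu[1]=1/2$. Thus $\gamma=\log2$.

By Wald's identity, the concatenation up to and including the first word with
$M=m_k$ has mean length $2^{k+1}m_k$. So its length exceeds $N_k/4$ with
probability at most $8\cdot4^{-k}$, which is summable. After its first letter
$1$, a $\nu$-random sequence is such a concatenation. Therefore, almost surely,
$2\tau_k\le N_k$ for all large $k$.
\end{proof}

\begin{remark}
For $b<1$ the sum in \eqref{eq:run} is bounded, so \eqref{eq:run} is
incompatible with $\e_n\to0$. The value $b=1$, at which $Dg$ is a similarity,
is thus the threshold for this construction.
\end{remark}

\begin{cor} \label{cor:horse}
Let $\Omega$ be as in Theorem~\ref{thm:ifs}(b). Every closed $3$-manifold has a
$C^{1,\Omega}$ diffeomorphism with a locally maximal hyperbolic set, conjugate
to the full $2$-shift, whose measure of maximal entropy is not exact
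dimensional.
\end{cor}

\begin{proof}
Take the IFS of Theorem~\ref{thm:ifs}(b), with attractor $A$, and write it as
in \eqref{eq:factor}. The maps $h_i$ are supported in the interior of
$Q:=[-2,2]^2$, and $S_0(Q)$, $S_1(Q)$ are disjoint subsets of that interior.
Let $J_0:=[0,\frac13]$ and $J_1:=[\frac23,1]$. Choose smooth functions
$\eta_i:\R\to[0,1]$ with disjoint compact supports and $\eta_i=1$ near $J_i$.
Then
\[
\Psi(z,y):=\big(z+\eta_0(y)h_0(z)+\eta_1(y)h_1(z),\ y\big)
\]
is a compactly supported $C^{1,\Omega}$ diffeomorphism of $\R^3$.
Lemma~\ref{lem:disc} gives a diffeomorphism $\Phi_0$ equal to $(S_i(z),3y-2i)$
near $Q\times J_i$. So $\Phi_0\circ\Psi$ equals $(f_i(z),3y-2i)$ near
$Q\times J_i$.

This is a horseshoe whose invariant set is the product of $A$ and the
middle-thirds Cantor set. Its measure of maximal entropy is the product of
$\mu$ and the Cantor measure. The lower and upper local dimensions of this
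product are those of $\mu$ increased by $\log2/\log3$. A smooth chart carries
the example to any $3$-manifold.
\end{proof}

\section{The Threshold for Hyperbolic Measures} \label{sec:main}

This section answers Question~\ref{q:er}. The example lives on a planar Cantor
set whose points are read as tapes of a machine. The part of the tape to the
left of the head gives the horizontal coordinate, and the rest gives the
vertical one. The runs of Section~\ref{sec:ifs} become long backward runs of
the head. They allow small shears to carry digits from one coordinate to the
other and back, so that at certain scales a ball displays more random digits
than at others.

A {\it tape} is a family $a=(a_p^\sigma)$ of zeros and ones, indexed by {\it
cells} $p\in\Z$ and {\it tracks} $\sigma\in\{0,1,2,3\}$. Cell $p$ is {\it
marked} if $a^3_p=1$. The {\it head} occupies one cell and has a {\it state}
$\ell\in\{1,2,3\}$. On an unmarked cell only state $1$ is allowed. The head
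moves as follows.
\begin{enumerate}
\item[(M1)] In state $1$: if its cell is marked and the next one is not, it
stays and enters state $2$. Otherwise it steps right.
\item[(M2)] In state $2$: if the preceding cell is unmarked, it stays and
enters state $3$. Otherwise it steps left.
\item[(M3)] In state $3$: it steps right, and enters state $1$ if the new cell
is unmarked.
\end{enumerate}
Thus the head travels to the right, except that it crosses each finite maximal
interval of marked cells three times: forward, backward and forward again.

Let $Z$ be the compact space of {\it configurations} $z=(a,\ell)$ with the head
at cell $0$. Making one move and renumbering the cells defines a map
$\Mo:Z\to Z$. It is a bijection, since every allowed pair of a cell and a state
has exactly one predecessor. Let $[z]_n$ be the set of configurations that
agree with $z$ in the state and on the cells $-n,\dots,n$. We call it a {\it
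cylinder of radius $n$}. With
$\hat a_p:=\sum_\sigma2^\sigma a_p^\sigma\in\{0,\dots,15\}$, define
\[
\Pi(a,\ell):=\Big(\sum_{p<0}\hat a_p\,32^{p},\ \
\ell+\sum_{p\ge0}\hat a_p\,32^{-p-1}\Big).
\]

\begin{lemma} \label{lem:move}
\begin{itemize}
\item[(a)] The image under $\Pi$ of a cylinder of radius $n$ has diameter at
most $32^{-n}$. Images of distinct such cylinders are at least $32^{-n-2}$
apart.
\item[(b)] There is a compactly supported $C^\infty$ diffeomorphism $\Phi_0$ of
$\R^2$ with $\Phi_0\circ\Pi=\Pi\circ\Mo$. Its derivative at $\Pi(z)$ is
$\diag(32^{-s},32^{s})$, where $s\in\{-1,0,1\}$ is the step of the head.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from $\sum_{n\ge1}15\cdot32^{-n}<1/2$. For (b), consider a set
of configurations defined by prescribing the state and the cells of a finite
interval containing $0$. The convex hull of its image is a box. If two such
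sets are disjoint, they differ in the state or in a cell prescribed by both, so
their boxes are disjoint. The map $\Mo$ sends the cylinders of radius $1$ onto
pairwise disjoint sets of this kind. On each cylinder it acts, in the
coordinates $\Pi$, as an affine map with the stated linear part. Now apply
Lemma~\ref{lem:disc}.
\end{proof}

We next let the machine rewrite cells far from the head. For integers
$e_k\ge k+4$, to be chosen below, set
\[
P_0:=1,\qquad m_k:=e_kP_{k-1},\qquad P_k:=2^{k+2}m_k\qquad(k\ge1).
\]
Let $\sigma_k\in\{0,1\}$ be the parity of $k$. A {\it $k$-gate} is a maximal
interval of marked cells of length $2m_k$. For a $k$-gate with midpoint
$o\in\Z+\frac12$, write
\[
p^*:=2o-p,\qquad L_j:=\{p\in\Z:(j-1)P_k<o-p<jP_k\}.
\]
The following operations are carried out at three moments of the passage
through this gate. Each ranges over all the indicated cells $p$.
\begin{enumerate}
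\item[(R1)] Head on the first cell, state $1$: add $a_p^{\sigma_k}$ to
$a^2_{p^*}$ for $p\in L_3$.
\item[(R2)] Head on the last cell, state $1$: subtract $a^2_{p^*}$ from
$a_p^{\sigma_k}$ for $p\in L_3$, and add $a^2_{p^*}$ to $a_p^{\sigma_{k+1}}$
for $p\in L_2$.
\item[(R3)] Head on the first cell, state $2$: subtract $a_p^{\sigma_{k+1}}$
from $a^2_{p^*}$ for $p\in L_2$.
\end{enumerate}
At all other moments nothing is rewritten. We denote the result by $\Rw z$, and
say that it is {\it defined} if all entries remain in $\{0,1\}$.

Suppose that, on arrival at the gate, track $2$ is zero on $L_3^*$ and track
$\sigma_{k+1}$ is zero on $L_2$. Then all three rewritings are defined. Their
combined effect is two transfers, each of which leaves zeros behind:
\begin{equation} \label{eq:transfer}
\begin{aligned}
\text{track $\sigma_k$ of $L_3$}&\ \longrightarrow\ \text{track $2$ of $L_3^*$},\\
\text{track $2$ of $L_2^*$}&\ \longrightarrow\ \text{track $\sigma_{k+1}$ of $L_2$}.
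\end{aligned}
\end{equation}

\begin{lemma} \label{lem:rewrite}
If $\Omega$ is not H\"older, then the $e_k$ can be chosen so that there is a
compactly supported map $E:\R^2\to\R^2$ of class $C^{1,\Omega}$ with
$\|DE\|\le1/2$, with $DE=0$ on $\Pi(Z)$, and with
\[
\Pi(\Rw z)=\Pi(z)+E(\Pi(z))\qquad\text{whenever $\Rw z$ is defined.}
\]
\end{lemma}

\begin{proof}
For a given $k$, the rules (R1)--(R3) consist of $4P_k$ elementary operations.
Each adds a source entry to a target entry or subtracts it. In every case the
source and the head are on the same side of $o$, the head is at distance
$m_k-\frac12$ from $o$, and the target cell is the mirror image of the source
cell. So if the source is at distance $n$ from the head, then the target is at
distance $n+2m_k-1$. Moreover $2m_k\le n\le3P_k$.

Fix one elementary operation. Let $\phi(z)$ be the change it makes in the sums
defining $\Pi(z)$, with $\phi(z):=0$ if the operation is not called for in $z$.
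This makes sense for all $z\in Z$, and $|\phi|\le4\cdot32^{-n-2m_k+1}$. Whether
the operation is called for is determined by $[z]_{2m_k}$. Hence $\phi$ is
constant on cylinders of radius $n$. By Lemma~\ref{lem:move}(a), we can extend
$\phi\circ\Pi^{-1}$ to $\R^2$ using Lemma~\ref{lem:smooth} with
$\delta=32^{-n-2}$.

The sum $E_k$ of these $4P_k$ extensions is smooth, locally constant near
$\Pi(Z)$, and supported within distance $1$ of $\Pi(Z)$. It satisfies
\[
\|E_k\|,\ \|DE_k\|\le\eta_k,\qquad \|D^2E_k\|\le\eta_k/s_k,
\]
where $\eta_k:=CP_k32^{-2m_k}$ and $s_k:=32^{-3P_k}$, with $C$ absolute.

Suppose that $e_1,\dots,e_{k-1}$ have been chosen. As $e_k$ runs through $\N$,
the number $s_k$ runs through a geometric progression, and
$32^{-m_k}=s_k^\alpha$ with $\alpha=2^{-k-2}/3$. By Lemma~\ref{lem:mod}(b),
there are arbitrarily large $e_k$ with $\Omega(s_k)\ge32^{-m_k}$. Take one for
which also $CP_k32^{-m_k}\le2^{-k-1}$. Then
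\[
\eta_k\le2^{-k-1}\min\{1,\Omega(s_k)\}.
\]
By Lemma~\ref{lem:mod}(a), the map $E:=\sum_kE_k$ has the required properties.
\end{proof}

We can now prove the main result.

\begin{theorem} \label{thm:main}
Let $\mathcal M$ be a closed smooth manifold of dimension $d\ge2$, and let
$\Omega$ be a modulus. The following statements are equivalent:
\begin{itemize}
\item[(i)] every ergodic hyperbolic measure of every $C^{1,\Omega}$
diffeomorphism of $\mathcal M$ is exact dimensional;
\item[(ii)] $\Omega$ is H\"older.
\end{itemize}
If $\Omega$ is not H\"older, then some $C^{1,\Omega}$ diffeomorphism of
$\mathcal M$ has an ergodic hyperbolic measure $\mu$ such that, almost
everywhere,
\begin{equation} \label{eq:gap}
\ld_\mu\le\frac{2\rho}5<\frac{7\rho}{15}\le\ud_\mu,
\qquad\text{where}\quad\rho:=\prod_{k\ge1}(1-2^{-k})>0 .
\end{equation}
\end{theorem}

\begin{remark}
The $k$-gates have to be long enough for Lemma~\ref{lem:rewrite}. They also
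have to satisfy $\sum m_k/P_k<\infty$, in order to leave room for random digits
of positive density. A H\"older modulus would force $m_k/P_k$ to stay away from
$0$, and the two demands would conflict.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
That (ii) implies (i) is Theorem~\ref{thm:BPS}. Assume that $\Omega$ is not
H\"older. By Lemmas~\ref{lem:move} and \ref{lem:rewrite},
\[
\Phi:=\Phi_0\circ(\id+E)
\]
is a compactly supported $C^{1,\Omega}$ diffeomorphism of $\R^2$, and
$\Phi(\Pi z)=\Pi(\Mo\Rw z)$ whenever $\Rw z$ is defined. We construct the
measure for $\Phi$ and pass to $\mathcal M$ at the end.
\vskip 2mm

\noindent Step 1. A random initial tape.
\vskip 1mm

A {\it grid} is a sequence of partitions of $\Z$, each refining the next, the
$k$th of which consists of intervals of length $P_k$. These intervals are the
{\it $k$-slots}. The grids form the odometer $\varprojlim\Z/P_k\Z$, and we
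choose one according to Haar measure.

For $k\ge1$, a $k$-slot consists of $2^{k+2}e_k$ slots of level $k-1$. Call the
first $2e_k$ and the last $2e_k$ of them {\it marginal}. They form the two {\it
margins} of the $k$-slot, each of length $2m_k$, and together make up a
proportion $2^{-k}$ of it. A slot is {\it live} if neither it nor any slot
containing it is marginal. A live $k$-slot contains
\[
D_k:=P_k\prod_{l=1}^k(1-2^{-l})
\]
live cells, and $D_k/P_k$ decreases to $\rho$. By the Borel--Cantelli lemma,
almost surely each cell lies in a live $k$-slot for all large $k$. The union of
these slots is then $\Z$.

Inside each live $(k+1)$-slot, $k\ge1$, number the live $k$-slots $1,\dots,r$
from left to right, and continue the numbering into the margins. For
$3\le j\le r+3$, mark the $2m_k$ cells nearest to the boundary between slots
$j$ and $j+1$. Call this interval {\it gate $j$}.

Such an interval occupies the outer half of a margin in each of two $k$-slots.
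The marked intervals of lower level in a $k$-slot lie in its live $(k-1)$-slots
and the four slots following them. Since $e_k\ge5$, distinct marked intervals
are neither overlapping nor adjacent. So each is indeed a $k$-gate. For gate
$j$, the sets $L_3,L_2,L_2^*,L_3^*$ are the slots $j-2$, $j-1$, $j+2$, $j+3$,
respectively.

Finally, attach independent fair bits to the cells of $\Z$, independently of
the grid. Write the bit of each live cell on its track $\sigma_1=1$. All other
entries of tracks $0,1,2$ are {\it empty}, that is, zero regardless of the
bits. The $D_k$ bits that start in a live $k$-slot form its {\it block}.
\vskip 2mm

\noindent Step 2. The passage of the head through a live slot.
\vskip 1mm

Let $S$ be a live $k$-slot, $k\ge1$. Its {\it internal evolution} starts from
the initial tape on $S$, lets the head cross $S$, and performs the rewritings
at the gates of level less than $k$. We claim the following.
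\begin{itemize}
\item[(a)] All sources and targets lie in $S$, and all rewritings are defined.
\item[(b)] At each moment, each entry of tracks $0,1,2$ in $S$ is empty or is a
copy of a bit of the block, and every bit of the block is present. The
placement of the bits depends only on $k$, the position of the head in $S$, and
its state.
\item[(c)] At the end, all these tracks except $\sigma_k$ are empty in $S$.
\end{itemize}
For $k=1$ nothing is rewritten and the claim is clear. Assume it for $k$, and
consider a live $(k+1)$-slot, numbered as in Step 1. We check, gate by gate,
that the block of slot $i$, $1\le i\le r$, has the following itinerary.
\begin{itemize}
\item While the head crosses slot $i$, the block undergoes the internal
evolution of that slot, and ends on track $\sigma_k$.
\item At gate $i+2$ it is transferred to track $2$ of slot $i+5$.
\item At gate $i+3$ it is transferred to track $\sigma_{k+1}$ of slot $i+2$,
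where it stays.
\end{itemize}

When the head reaches gate $j$, slot $j+3$ has not been touched, so its track
$2$ is empty. Track $\sigma_{k+1}$ of slot $j-1$ is empty by (c), or because
that slot is marginal. Hence \eqref{eq:transfer} applies. It transfers blocks
$j-2$ and $j-3$, when they exist, and nothing else. Each bit is copied before
it is erased.

Among the $k$-gates, slot $j$ is altered only by gates $j-3$, $j-2$, $j+1$ and
$j+2$. Whatever gate $j-3$ writes there is removed by gate $j-2$, before the
head enters slot $j$. Gates $j+1$ and $j+2$ are reached after the head has left
slot $j$ for good. Consequently:
\begin{itemize}
\item[(d)] While the head is in a live $k$-slot, the content of that slot is
the one given by its own internal evolution.
\end{itemize}
This confirms the itinerary. Only the slots $1,\dots,r+6$ are involved, and
they lie in the $(k+1)$-slot. Statements (a)--(c) follow for $k+1$.
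\vskip 2mm

\noindent Step 3. An ergodic hyperbolic measure.
\vskip 1mm

Let $\xi$ denote the grid together with the bits, and let $\mathbb P$ be its
law. It is ergodic under translation, being the product of an ergodic and a
mixing measure. Let $\mathcal Y$ be the set of pairs $(\xi,\ell)$, where $\ell$
is a state allowed at cell $0$. Let $\lambda$ be the product of $\mathbb P$ and
counting measure, restricted to $\mathcal Y$ and normalized.

The motion of the head, with renumbering, defines a bijection $T$ of
$\mathcal Y$. Piecewise it is a translation of $\xi$ combined with a change of
state, so it preserves $\lambda$. All gates are finite, so the two-sided path
of the head visits every allowed pair of a cell and a state. A $T$-invariant
set is therefore determined by a translation invariant set of $\xi$. Hence
$\lambda$ is ergodic.

For $y\in\mathcal Y$ and large $k$, run the internal evolution of the live
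$k$-slot containing $0$ until the head arrives at cell $0$ in the given state.
By (d), the resulting finite tapes extend one another as $k$ grows. They
define, almost surely, a configuration $\Theta(y)\in Z$. By (a) and the
construction, $\Rw\Theta(y)$ is defined and $\Theta(Ty)=\Mo\Rw\Theta(y)$. Put
\[
\nu:=\Theta_*\lambda,\qquad \mu:=\Pi_*\nu .
\]
Then $\mu$ is an ergodic invariant measure of $\Phi$.

Since $DE=0$ on $\Pi(Z)$, we have $D\Phi^n=\diag(32^{-p_n},32^{p_n})$ almost
everywhere, where $p_n$ is the displacement of the head after $n$ moves. By the
ergodic theorem, $p_n/n$ converges to a constant $v$. Each cell is visited at
most three times. So $n\le3p_n+O(1)$ at the infinitely many times when the head
is on an unmarked cell, and $v\ge1/3$. The Lyapunov exponents $\pm v\log32$ are
non-zero.
\vskip 2mm

\noindent Step 4. The number of bits visible at two scales.
\vskip 1mm

Let $G_k\subseteq\mathcal Y$ be the event that cell $0$ is not in a $k$-gate
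and lies in a live $k$-slot whose number $j$ satisfies $5\le j\le r-2$. Then
\[
\lambda(\mathcal Y\setminus G_k)\le
3\Big(\frac{2m_k}{P_k}+\sum_{l>k}2^{-l}+\frac{6P_k}{P_{k+1}}\Big)\longrightarrow0 .
\]
On $G_k$ the gates up to $j-1$ have been passed, and gate $j$ has not been
reached. By Step 2, block $i$ is then
\begin{equation} \label{eq:where}
\begin{cases}
\text{in slot } i+2 &\text{if } i\le j-4,\\
\text{in slot } j+2 &\text{if } i=j-3,\\
\text{in slot } i &\text{if } i\ge j-2.
\end{cases}
\end{equation}

In particular, the five slots $j-2,\dots,j+2$ contain the seven blocks
$j-4,\dots,j+2$. These slots lie within distance $3P_k$ of the head. Given the
grid and the state, the $7D_k$ bits of these blocks are independent and occupy
known entries. Therefore
\begin{equation} \label{eq:small}
\lambda(G_k\cap\Theta^{-1}\mathcal C)\le2^{-7D_k}\le2^{-7\rho P_k}
\qquad\text{for every cylinder $\mathcal C$ of radius }3P_k .
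\end{equation}

Next consider the cells within distance $m_{k+1}=e_{k+1}P_k$ of the head. They
lie in the slots $j-e_{k+1},\dots,j+e_{k+1}$. These slots belong to the same
$(k+1)$-slot and avoid the outer halves of its margins, so they meet no gate of
level greater than $k$. By \eqref{eq:where} they contain at most $2e_{k+1}+3$
blocks. Their marks, and the placement of the bits in them, are determined by
the state and the position of the head in the $(k+1)$-slot. Hence $\Theta(G_k)$
is covered by at most
\begin{equation} \label{eq:few}
3P_{k+1}\,2^{(2e_{k+1}+3)D_k}=2^{(2\rho+o(1))m_{k+1}}
\end{equation}
cylinders of radius $m_{k+1}$. Here we used $e_{k+1}\to\infty$ and
$\log P_{k+1}=o(m_{k+1})$.
\vskip 2mm

\noindent Step 5. The local dimensions.
\vskip 1mm

By Lemma~\ref{lem:move}(a), the numbers $\ld_\mu(\Pi z)$ and $\ud_\mu(\Pi z)$
are the lower and upper limits of $-\log_2\nu[z]_n/(5n)$.

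Suppose that $\ld_\mu>2\rho/5$ on a set of positive measure. Then there are
$\delta>0$, $n_0$ and a set $W\subseteq Z$ with $\nu(W)>0$ such that
$\nu[z]_n\le2^{-(2\rho+\delta)n}$ for $z\in W$ and $n\ge n_0$. By
\eqref{eq:few},
\[
\nu(W)\le\lambda(\mathcal Y\setminus G_k)+2^{(-\delta+o(1))m_{k+1}}\longrightarrow0,
\]
a contradiction.

Suppose that $\ud_\mu<7\rho/15$ on a set of positive measure. Then there are
$\delta>0$, $n_0$ and $W$ with $\nu(W)>0$ such that
$\nu[z]_n\ge2^{-(7\rho/3-\delta)n}$ for $z\in W$ and $n\ge n_0$. For large $k$,
the set $W$ thus meets at most $2^{(7\rho-3\delta)P_k}$ cylinders of radius
$3P_k$. By \eqref{eq:small},
\[
\nu(W)\le\lambda(\mathcal Y\setminus G_k)+2^{-3\delta P_k}\longrightarrow0,
\]
again a contradiction. This proves \eqref{eq:gap}.
\vskip 2mm

\noindent Step 6. Passage to the manifold.
\vskip 1mm

If $d>2$, write points of $\R^d$ as $(x,y)\in\R^2\times\R^{d-2}$. In the proof
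of Lemma~\ref{lem:move}(b), multiply each box by $[-1,1]^{d-2}$ and each affine
map by $y\mapsto y/2$. Replace $\id+E$ by $(x,y)\mapsto(x+\eta(y)E(x),y)$,
where $\eta:\R^{d-2}\to[0,1]$ is smooth, compactly supported and equal to $1$
near $0$. The measure $\mu$, placed on $\R^2\times\{0\}$, is ergodic for the
resulting diffeomorphism and has the same local dimensions. The additional
exponents equal $-\log2$.

In all cases we have a compactly supported $C^{1,\Omega}$ diffeomorphism of
$\R^d$. Transport it to $\mathcal M$ by a smooth chart and extend it by the
identity. This changes neither the exponents nor the local dimensions.
\end{proof}

\section{Open Problems} \label{sec:op}

Theorem~\ref{thm:ifs} reaches every non-H\"older modulus with a suitable
ergodic measure, but only the moduli $|\log r|^{-s}$ with a stationary measure.
The reason is that the longest run among $n$ independent letters has length of
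order $\log n$.

\begin{question}
Suppose that $\Omega(r)=O(|\log r|^{-s})$ for every $s>0$. Is each stationary
measure of a strongly separated IFS of $C^{1,\Omega}$ diffeomorphisms exact
dimensional?
\end{question}

For a smooth surface diffeomorphism, Young's formula \cite{Y} gives the local
dimension of an ergodic measure with entropy $h$ and exponents
$\lambda^-<0<\lambda^+$ as $h/\lambda^++h/|\lambda^-|$. By
Theorem~\ref{thm:main}, in class $C^1$ this number cannot always equal both
local dimensions.

\begin{question}
For a $C^1$ surface diffeomorphism, must Young's formula still give the lower
local dimension almost everywhere?
\end{question}

All the measures constructed here are carried by Cantor sets of zero volume,
and we have not examined the orbits of Lebesgue typical points.

\begin{question}
Can an ergodic hyperbolic measure of a $C^1$ diffeomorphism fail to be exact
dimensional when its basin has positive volume?
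\end{question}

\begin{thebibliography}{99}

\bibitem{BBFLX} S. Baker, A. Banaji, D.-J. Feng, C.-K. Lai and Y. Xiong,
Distinct dimensions for attractors of bi-Lipschitz iterated function systems,
arXiv:2509.22084.

\bibitem{BK} B. B\'ar\'any and A. K\"aenm\"aki, Ledrappier--Young formula and
exact dimensionality of self-affine measures, {\it Adv. Math.} 318 (2017),
88--129.

\bibitem{BPS} L. Barreira, Ya. Pesin and J. Schmeling, Dimension and product
structure of hyperbolic measures, {\it Ann. of Math.} 149 (1999), 755--783.

\bibitem{Bo} J. Bochi, Genericity of zero Lyapunov exponents, {\it Ergodic
Theory Dynam. Systems} 22 (2002), 1667--1696.

\bibitem{BCS} C. Bonatti, S. Crovisier and K. Shinohara, The $C^{1+\alpha}$
hypothesis in Pesin theory revisited, {\it J. Mod. Dyn.} 7 (2013), 605--618.

\bibitem{ER} J.-P. Eckmann and D. Ruelle, Ergodic theory of chaos and strange
attractors, {\it Rev. Modern Phys.} 57 (1985), 617--656.

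\bibitem{F} D.-J. Feng, Dimension of invariant measures for affine iterated
function systems, {\it Duke Math. J.} 172 (2023), 701--774.

\bibitem{FH} D.-J. Feng and H. Hu, Dimension theory of iterated function
systems, {\it Comm. Pure Appl. Math.} 62 (2009), 1435--1500.

\bibitem{Hi} M. W. Hirsch, {\it Differential Topology}, Springer, 1976.

\bibitem{Hu} J. E. Hutchinson, Fractals and self-similarity, {\it Indiana Univ.
Math. J.} 30 (1981), 713--747.

\bibitem{LM} F. Ledrappier and M. Misiurewicz, Dimension of invariant measures
for maps with exponent zero, {\it Ergodic Theory Dynam. Systems} 5 (1985),
595--610.

\bibitem{LY} F. Ledrappier and L.-S. Young, The metric entropy of
diffeomorphisms, Part II, {\it Ann. of Math.} 122 (1985), 540--574.

\bibitem{LSSV} K. Le\'sniak, N. Snigireva, F. Strobin and A. Vince, Transition
phenomena for the attractor of an iterated function system, arXiv:2205.01185.

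\bibitem{Mo} C. Moore, Generalized shifts: unpredictability and undecidability
in dynamical systems, {\it Nonlinearity} 4 (1991), 199--230.

\bibitem{PW} Ya. Pesin and H. Weiss, On the dimension of deterministic and
random Cantor-like sets, symbolic dynamics, and the Eckmann--Ruelle conjecture,
{\it Comm. Math. Phys.} 182 (1996), 105--153.

\bibitem{Pu} C. Pugh, The $C^{1+\alpha}$ hypothesis in Pesin theory, {\it Publ.
Math. Inst. Hautes \'Etudes Sci.} 59 (1984), 143--161.

\bibitem{SA} {\it Self-affine sets with distinct lower and upper box
dimensions}, preprint (2026), arXiv:2612.11237.

\bibitem{WC} J. Wang and Y. Cao, The Hausdorff dimension estimation for an
ergodic hyperbolic measure of $C^1$-diffeomorphism, {\it Proc. Amer. Math.
Soc.} 144 (2016), 119--128.

\bibitem{Y} L.-S. Young, Dimension, entropy and Lyapunov exponents, {\it
Ergodic Theory Dynam. Systems} 2 (1982), 109--124.

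\end{thebibliography}

\end{document}
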